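\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Ending Webs and Limits of Anosov Representations of Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \newline}
\def\H{\mbox{\boldmath{$H$}}}
\def\P{\mbox{\boldmath{$P$}}}
\def\R{\mbox{\boldmath{$R$}}}
\def\Z{\mbox{\boldmath{$Z$}}}
\def\gap{{\rm gap}}
\def\tr{{\rm tr}\,}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a closed surface group and let $\cal A$ be the set of
Anosov representations of $\Gamma$ into $SL_3(\R)$. This paper describes
what happens at the boundary of $\cal A$. Every boundary representation
is still a quasi-isometric embedding. The Anosov property fails only
along an {\it ending web\/}, a set of geodesics which resembles a
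lamination but allows certain crossings. In particular, all but finitely
many primitive conjugacy classes remain loxodromic.
\end{abstract}

\section{Introduction}

Let $S$ be a closed oriented hyperbolic surface of genus $g$, and let
$\Gamma=\pi_1(S)$. Let ${\cal A} \subset {\rm Hom}(\Gamma,SL_3(\R))$ be
the open set of Anosov representations. The members of the closure
$\overline{\cal A}$ act discretely and faithfully on the symmetric space
$X=SL_3(\R)/SO(3)$. The subject of this paper is the boundary
$\partial{\cal A}=\overline{\cal A}-{\cal A}$.

The Hitchin representations form a closed set [{\bf CG\/}], so they
contribute nothing to $\partial \cal A$. The other Anosov
representations were first studied by T. Barbot [{\bf Bar\/}]. They
include the small deformations of Fuchsian groups in $SL_2(\R)$, and
also the unbounded families of [{\bf BD\/}]. Like quasi-Fuchsian groups,
they can degenerate. A quasi-Fuchsian group degenerates along simple
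closed curves and ending laminations [{\bf T\/}], and one would like to
know what plays this role in $SL_3(\R)$.

The answer is known for some special families. For the modular group,
R. Schwartz [{\bf S1\/}], [{\bf S2\/}], building on [{\bf BLV\/}],
describes a $3$-dimensional component of Anosov representations into
${\rm Isom}(X)$. Its boundary consists of the Pappus representations of
[{\bf S0\/}], and one reaches it when a single element turns parabolic.
For compact triangle reflection groups, G.-S. Lee, J. Lee and
F. Stecker [{\bf LLS\/}] show that one reaches the boundary when the
Coxeter element acquires a repeated eigenvalue. For reducible
representations, Barbot gives a criterion in terms of the stable norm.
Recently M. Bobb and J. Farre [{\bf BF\/}] found ending laminations for a
related class of reducible representations in higher dimensions. I do
not know of an earlier description of the general irreducible point of
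$\partial \cal A$.

Here I treat all of $\partial \cal A$, in every genus. The first result
is the opposite of what happens in rank one, where a boundary group is
never quasi-isometrically embedded.

\begin{theorem}
\label{qi}
For every $\rho \in \overline{\cal A}$, the orbit map $\Gamma \to X$ is
a quasi-isometric embedding.
\end{theorem}

So no curve is ever pinched to translation length zero, and there are
no degenerate groups in the Kleinian sense. For instance, a mapping
class which fixes the conjugacy class of some $\rho \in \overline{\cal A}$
has finite order, because it permutes the finitely many curves of
translation length below any given bound.

What degenerates is the gap between consecutive eigenvalues. Order the
eigenvalues of $\rho(\gamma)$ so that
$|\lambda_1| \geq |\lambda_2| \geq |\lambda_3|$, and set
$$\gap(\gamma)=\log|\lambda_1/\lambda_2|.$$
Say that $\rho$ is {\it dominated\/} over a closed flow-invariant subset
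of $T^1S$ if, along the geodesics in this subset, the ratio of the two
top singular values of the holonomy grows at a uniform exponential rate.
Being Anosov means being dominated over all of $T^1S$. See \S \ref{anosov}.

A spin structure on $S$ lets us take square roots of unit tangent
vectors. A {\it web\/} is a closed set of oriented geodesics along which
one can choose these square roots so that, wherever two geodesics cross,
the chosen roots make an obtuse angle. The formal definition is in
\S \ref{webdef}. Every oriented geodesic lamination is a web.

\begin{theorem}
\label{main}
Let $\rho \in \partial \cal A$ be irreducible, or more generally
completely reducible. Then $\rho$ has a canonical nonempty web
$W \subset T^1S$ with the following properties.
\begin{enumerate}
\item $\rho$ is not dominated over $W$.
\item For each open neighborhood $U$ of $W$ there is some $c>0$ such that
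$$\gap(\gamma) \geq c\,\tau_U(\gamma)$$
for all nontrivial $\gamma \in \Gamma$. Here $\tau_U(\gamma)$ is the time
that the oriented closed geodesic of $\gamma$ spends outside $U$.
\end{enumerate}
\end{theorem}

I call $W$ the {\it ending web\/} of $\rho$. By Theorem \ref{main}, a
completely reducible limit of Anosov representations is Anosov as soon
as it is dominated over every web. The next result says that webs are
about as thin as laminations.

\begin{theorem}
\label{thin}
The geodesic flow on a web has zero entropy, and it has at most $48g-24$
ergodic invariant probability measures.
\end{theorem}

\begin{corollary}
\label{finite}
Let $\rho \in \overline{\cal A}$. Up to inversion, there are at most
$48g-24$ conjugacy classes of primitive elements $\gamma$ for which
$\rho(\gamma)$ fails to have three eigenvalues of distinct moduli.
\end{corollary}

Theorem \ref{main} is false with laminations in place of webs. To see
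this, restrict a boundary representation from [{\bf LLS\/}] to a normal
surface subgroup of finite index. By Statement 2, the set $W$ contains
the suitably oriented axes of all the conjugates of the Coxeter element.
Such an axis meets some mirror obliquely, and so it crosses its own
reflection.

Webs are already present inside $\cal A$. In [{\bf S1\/}], Schwartz
compares his patterns of geodesics to pleated planes. The following
result gives something like a bending locus for closed surfaces.

\begin{theorem}
\label{bend}
Let $\rho \in \cal A$ be irreducible and not Hitchin, with limit curve
$\xi$ in the projective plane. Consider the geodesics $(x,y)$ such that
the line through $\xi(x)$ and $\xi(y)$ crosses the curve only at
$\xi(x)$, and at most touches it elsewhere. These geodesics form a
nonempty web.
\end{theorem}

All the geometry comes from one sign condition. A non-Hitchin limit
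curve is {\it anti-convex\/}: each line of the dual curve crosses it
exactly once. A weak form of this condition survives in the limit. For
smooth anti-convex curves, G. Thorbergsson and M. Umehara [{\bf TU\/}]
use a non-crossing property of supporting lines, and Lemma \ref{cross}
below is a version of that idea. Restrictions on crossings also appear
in C. Reid's work [{\bf R\/}] on a different kind of boundary, the one at
infinity of the Hitchin component.

I do not settle Barbot's question of whether every non-Hitchin member of
$\cal A$ deforms within $\cal A$ to a reducible one. Nor do I determine
which webs occur as ending webs.
\newline

Here is the plan of the paper.
\begin{itemize}
\item In \S 2, I define webs and prove Theorem \ref{thin}. This only
involves the hyperbolic plane.
\item In \S 3, I collect the facts we need about Anosov representations.
\item In \S 4, I define $W$ and prove the two numbered statements of
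Theorem \ref{main}. At this stage $W$ might be all of $T^1S$.
\item In \S 5, I study the flags attached to an irreducible limit, and
prove Theorem \ref{qi} in that case.
\item In \S 6, I show that $W$ is a web in the irreducible case, and
prove Theorem \ref{bend}.
\item In \S 7, I treat the reducible case and assemble the proofs.
\end{itemize}

\section{Webs}

\subsection{Basic Definitions}
\label{webdef}

Write $S=\H^2/\Gamma$. We identify the circle at infinity with
$C=\R/\pi\Z$, and its double cover with $\widehat C=\R/2\pi\Z$. The
action of $\Gamma$ on $C$ is minimal. A {\it spin structure\/} is a lift
of this action to $\widehat C$. There are finitely many of these, and
each commutes with the {\it antipodal map\/} $t \to t+\pi$.

An oriented geodesic of $\H^2$ is a pair $(x,y)$ of distinct points of
$C$. We call $x$ the {\it tail\/} and $y$ the {\it head\/}. We identify
closed $\Gamma$-invariant sets of oriented geodesics with closed
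flow-invariant subsets of $T^1S$. A {\it lifted geodesic\/} is a pair
$(x,y)$ of points of $\widehat C$ with $x<y<x+\pi$. Each oriented
geodesic has two lifts, which are antipodal.
\newline
\newline
{\bf Definition:\/}
Fix a spin structure. Let $\widehat W$ be a closed $\Gamma$-invariant
set of lifted geodesics, no two of which satisfy
\begin{equation}
\label{acute}
x<x'<y<y'<x+\pi.
\end{equation}
The set $W$ of underlying oriented geodesics is a {\it web\/}. The
members of $W$ or $\widehat W$ are its {\it leaves\/}.
\newline

Equation \ref{acute} says that the geodesics cross and that their square
roots make an acute angle. This is an open condition. So, if a set of
lifted geodesics avoids it, then so does the closure of the set.

Here is a consequence which does not mention spin. Suppose that three
leaves cross pairwise and have consecutive tails. They have lifts with
$$x_1<x_2<x_3<y_1<y_2<y_3<x_1+\pi.$$
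Either two of these lifts belong to $\widehat W$, or two of their
antipodes do. Both options are forbidden. Hence the heads and tails of
three pairwise crossing leaves alternate around $C$. Four pairwise
crossing geodesics always include three which do not alternate, so a web
has no four pairwise crossing leaves.

\subsection{Counting Invariant Measures}

Now we prove Theorem \ref{thin}. We adapt the classical argument that a
measured lamination is determined by its weights on a train track.
Compare [{\bf K\/}] and [{\bf T\/}].

An invariant probability measure on $W$ corresponds to a
$\Gamma$-invariant Radon measure on the space of oriented geodesics. We
pull this back to the space of lifted geodesics and restrict it to
$\widehat W$. Distinct ergodic measures give nonzero, mutually singular
measures $\mu_1,...,\mu_k$ on $\widehat W$. We want to bound $k$.

By Fubini's Theorem, there is a point of $S$ such that the geodesics
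through it have measure zero for each $\mu_i$. Take a geodesic
triangulation of $S$ with this point as its only vertex, for instance a
subdivided Delaunay decomposition. It has $6g-3$ edges. Lift it to
$\H^2$, and ignore the leaves which hit vertices.
\newline
\newline
{\bf Sheets:\/}
Fix an edge $e$ and a direction of crossing. There are points
$a<b<a+\pi$, lying over the ends of the geodesic extending $e$, with the
following property. Each lifted geodesic which crosses $e$ in this
direction either lies in $(a,b) \times (b,a+\pi)$ or is antipodal to one
that does. This divides the leaves of $\widehat W$ which cross $e$ in
this direction into two {\it sheets\/}. Two leaves of one sheet cannot
cross, because they would satisfy Equation \ref{acute}. So each sheet is
ordered from left to right along $e$.

A leaf exits the next triangle through the left edge or the right edge.
This splits each sheet into two {\it turns\/}. Since the leaves of a
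sheet are disjoint, the left turn precedes the right turn. The geodesics
crossing two given sides of a triangle in a given order form a connected
set, so each turn is contained in a single sheet of its exit edge. It has
the same ordering there. Likewise, each sheet is the union of two
incoming turns, the one from the left preceding the one from the right.
Modulo $\Gamma$, the number of turns is
$$(6g-3) \times 2 \times 2 \times 2=48g-24.$$

\begin{lemma}
\label{weights}
An invariant Radon measure $\mu$ on $\widehat W$, for which the leaves
through vertices have measure zero, is determined by the measures of the
turns.
\end{lemma}

\startproof
Give each sheet $\Sigma$ an interval $I_\Sigma=(0,\mu(\Sigma))$. The
quantile function is an order-preserving map
$Q_\Sigma: I_\Sigma \to \Sigma$, defined almost everywhere, which sends
Lebesgue measure to $\mu$. Each turn occupies an initial or terminal
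subinterval of the interval of its sheet, and also of the interval of the
next sheet. Let $f$ translate the first subinterval to the second. The
piecewise translation $f$ depends only on the measures of the turns.

On the two subintervals, the maps $Q$ are both the quantile function of
the turn. Hence $Q \circ f=Q$ almost everywhere. The bi-infinite sequence
of sheets visited by a leaf therefore has the same distribution, under
$\mu$, as the sequence of intervals visited by an $f$-orbit. This
sequence determines the leaf, so $f$ determines $\mu$.
\endproof

A linear relation among the $k$ vectors of turn measures would give two
different non-negative combinations of the $\mu_i$ with the same turn
measures. By Lemma \ref{weights} there is no such relation. Hence
$k \leq 48g-24$.

Modulo $\Gamma$, the map $f$ is an exchange of finitely many intervals,
so it has zero entropy. The proof above shows that the return map of the
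flow to the edges is a factor of $f$. By Abramov's formula and the
variational principle, the flow on $W$ has zero entropy. This proves
Theorem \ref{thin}.

\section{Geometric Preliminaries}

\subsection{Anosov Representations}
\label{anosov}

{\bf Matrices:\/}
Let $\sigma_1 \geq \sigma_2 \geq \sigma_3$ be the singular values of a
nonzero matrix $A$, so that $\|A\|=\sigma_1$. Define
$$r(A)=\sigma_2/\sigma_1=\|\wedge^2A\|/\|A\|^2.$$
This lies in $[0,1]$, and it vanishes exactly when $A$ has rank $1$. We
have
\begin{equation}
\label{submult}
\|AB\| \geq \delta\|A\|\|B\| \quad \Longrightarrow \quad
r(AB) \leq \delta^{-2}r(A)r(B).
\end{equation}
For $A \in SL_3(\R)$, the distance that $A$ moves the origin of $X$ is
comparable to $\log(\|A\|\|A^{-1}\|)$. We write $lA$ for the composition
of a covector $l$ with $A$. We denote the projective plane and its dual
by $\P$ and $\P^*$.
\newline
\newline
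{\bf Holonomy:\/}
Fix $o \in \H^2$. Fix a $\Gamma$-equivariant map $\eta:\H^2 \to \Gamma$
such that $\eta(o)=1$ and $\eta(z)o$ is within a bounded distance of
$z$. Given a representation $\rho$ and a unit speed geodesic $\alpha$, set
$$M(s,t)=\rho\big(\eta(\alpha(s))^{-1}\eta(\alpha(t))\big).$$
This only depends on the projection of $\alpha$ to $S$, and
$M(s,t)M(t,u)=M(s,u)$. Up to bounded factors, $M(s,t)$ is parallel
transport from $\alpha(t)$ to $\alpha(s)$ in the flat bundle. We call
$\alpha$ {\it centered at time $t$\/} if $\eta(\alpha(t))=1$. We say that
$\rho$ is {\it dominated\/} over $Z \subset T^1S$ if there are $a,b>0$
such that
\begin{equation}
\label{dom}
r(M(s,t)) \leq be^{-a(t-s)}
\end{equation}
for all geodesics in $Z$ and all $s<t$.
\newline
\newline
{\bf Known Results:\/}
We use the following facts. Let $\ell(\gamma)$ be the length of the closed
geodesic of $\gamma$.
\begin{enumerate}
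\item $\rho$ is Anosov if and only if it is dominated over $T^1S$
[{\bf KLP\/}], [{\bf BPS\/}]. This happens if and only if there is some
$c>0$ with $\gap(\gamma) \geq c\,\ell(\gamma)$ for all $\gamma$
[{\bf KP\/}].
\item If $\rho$ is dominated over a closed invariant set $Z$, then
Equation \ref{dom} holds, with new constants, for all orbit segments
contained in some neighborhood of $Z$. Indeed, by [{\bf BG\/}] there is a
dominated splitting over $Z$, and a strictly invariant cone field for an
iterate extends to a neighborhood.
\item An Anosov representation has continuous injective equivariant maps
$\xi:C \to \P$ and $\xi^*:C \to \P^*$ such that $\xi(t) \in \xi^*(s)$ if
and only if $s=t$. For $\gamma \neq 1$, the eigenvalues of $\rho(\gamma)$
have distinct moduli, and $\xi$ sends the attracting point of $\gamma$ to
that of $\rho(\gamma)$ [{\bf Lab\/}], [{\bf GW\/}].
\item The holonomies of convex projective structures on $S$ are the
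Hitchin representations. They form a closed set [{\bf CG\/}] and they
are Anosov [{\bf Lab\/}].
\item A limit of discrete faithful representations of $\Gamma$ is
discrete and faithful [{\bf GM\/}].
\end{enumerate}

\subsection{The Sign Condition}
\label{odd}

Let $\rho$ be Anosov. Lift $\xi$ and $\xi^*$ to continuous families of
unit vectors $p(t)$ and unit covectors $l(t)$, with $t \in \R$. The
pairing $l(s)p(t)$ does not vanish on the strip $s<t<s+\pi$, so we can
arrange that
\begin{equation}
\label{strict}
l(s)p(t)>0, \hskip 30 pt s<t<s+\pi.
\end{equation}
Then $p(t+\pi)=\epsilon p(t)$ and $l(t+\pi)=\epsilon l(t)$, with the same
sign $\epsilon$. We call $\rho$ {\it odd\/} if $\epsilon=-1$. The
dichotomy in the next lemma goes back to [{\bf Bar\/}].

\begin{lemma}
\label{dich}
An Anosov representation is either Hitchin or odd. An odd representation
determines a spin structure for which $\rho(\gamma)p(t)$ and
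$l(t)\rho(\gamma)^{-1}$ are positive multiples of $p(\gamma t)$ and
$l(\gamma t)$. In the odd case the middle eigenvalue of each
$\rho(\gamma)$ is positive.
\end{lemma}

\startproof
Suppose $\epsilon=1$. Then the embedded circles $\xi$ and $\xi^*$ are
contractible, so neither lies in a line. Also $l(s)p(t) \geq 0$ for all
$s,t$. Hence the convex cone spanned by the vectors $p(t)$ gives an
invariant properly convex open set in $\P$. The quotient is a surface
with fundamental group $\Gamma$, so $\rho$ is Hitchin.

Suppose $\epsilon=-1$. Then $p$ embeds $\widehat C$ in the sphere of
rays as an invariant curve. This defines the spin structure, and
Equation \ref{strict} gives the statement about $l$. On $\widehat C$, an
element $\gamma \neq 1$ fixes either all or none of the four lifts of its
fixed points. Hence $\lambda_1$ and $\lambda_3$ have the same sign, and
$\lambda_2>0$.
\endproof

\subsection{Limit Operators}

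From now on $\rho \in \overline{\cal A}$. Suppose that
$$\gamma_n^{-1}o \to x \in C, \hskip 25 pt \gamma_no \to y \in C,
\hskip 25 pt \rho(\gamma_n)/\|\rho(\gamma_n)\| \to A.$$
We call any nonzero multiple of $A$ a {\it limit operator\/} with
{\it tail\/} $x$ and {\it head\/} $y$. We allow $x=y$. In this situation
the maps $\gamma_n$ converge to the constant $y$, locally uniformly on
$C-\{x\}$.

By Fact 5 we have $\|\rho(\gamma_n)\| \to \infty$, so limit operators are
singular. The set of triples $(A,x,y)$ with $\|A\|=1$ is compact.

Here is how limit operators will arise. Suppose that a sequence of
geodesics, centered at time $0$, converges to $(x,y)$. Let
$t_n \to \infty$. Then any limit of the normalized matrices $M(0,t_n)$ has
head $y$, and any limit of the normalized matrices $M(-t_n,0)$ has
tail $x$.

\section{The Ending Set}

\subsection{Two Kinds of Bad Geodesics}

Let $(x,y)$ be an oriented geodesic.
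\begin{itemize}
\item We call $(x,y)$ {\it null\/} if $AB=0$ for some limit operator $A$
with tail $x$ and some limit operator $B$ with head $y$.
\item We call $(x,y)$ {\it planar\/} if some limit operator with tail $x$
and head $y$ is a projection of rank $2$.
\end{itemize}
For example, suppose that $|\lambda_1|=|\lambda_2|>|\lambda_3|$ for
$\rho(\gamma)$. Then the axis of $\gamma$ is null if there is a Jordan
block, and planar otherwise.

We define $W$ to be the closure of the set of null and planar geodesics.
This set is $\Gamma$-invariant. In the next two lemmas,
$K \subset T^1S$ is a compact set disjoint from $W$.

\begin{lemma}[Junction]
There are $\delta \in (0,1)$ and $T \geq 1$ such that
$$\|M(s,u)\| \geq \delta\|M(s,t)\|\|M(t,u)\|$$
whenever the geodesic is in $K$ at time $t$, and $t-s \geq T$ and
$u-t \geq T$.
\end{lemma}

\startproof
Take counterexamples with $\delta \to 0$ and $T \to \infty$, centered at
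the middle time. A subsequence converges to a null geodesic which meets
$K$. This is a contradiction.
\endproof

The next proof is a form of the classical argument that a compact
semigroup has an idempotent. See [{\bf BKM\/}] for a related use of
closed semigroups of matrices.

\begin{lemma}[Gap]
For each $\epsilon>0$ there is an $N$ with the following property. If a
geodesic is in $K$ at times $t_0,...,t_N$, and $t_{i+1}-t_i \geq 1$ for
all $i$, then $r(M(t_0,t_N))<\epsilon$.
\end{lemma}

\startproof
Suppose not. Take a counterexample with $N=n^2$ and keep every $n$th
time. This gives times $t_0<...<t_n$, at least $n$ apart, with
$r(M(t_0,t_n)) \geq \epsilon$. Once $n \geq T$, the Junction Lemma and
Equation \ref{submult} give $r(M(t_i,t_j)) \geq \delta^4\epsilon$ for all
$i<j$.

Let $n \to \infty$ along a diagonal subsequence. We can arrange that the
geodesic, when centered at time $t_i$, has tangent vector at that time
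converging to some $w_i \in T^1\H^2$. The vectors $w_i$ lie in a compact
set over $K$. Let $(x_i,y_i)$ be the geodesic through $w_i$. We can also
arrange that the normalized matrices $M(t_i,t_j)$ converge to limit
operators $A_{ij}$, with tail $x_j$ and head $y_i$. We have
$$r(A_{ij}) \geq \delta^4\epsilon, \hskip 30 pt
A_{ij}A_{jk} \in [\delta,1]\,A_{ik}.$$

Now restrict to an infinite set of indices along which $w_i \to w$, and
$A_{ij} \to F_i$ as $j \to \infty$ for each $i$, and $F_i \to E$. Letting
$k$, then $j$, then $i$ tend to infinity, we get
$$A_{ij}F_j \in [\delta,1]F_i, \hskip 20 pt
F_iE \in [\delta,1]F_i, \hskip 20 pt E^2 \in [\delta,1]E.$$
The matrix $E$ is a limit operator whose tail and head are those of the
geodesic through $w$. It is singular, and $r(E)>0$. So a multiple of $E$
is a projection of rank $2$. We have found a planar geodesic which meets
$K$, a contradiction.
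\endproof

\subsection{The Two Estimates}

\begin{lemma}
\label{est2}
For each open neighborhood $U$ of $W$ there is some $c>0$ such that
$\gap(\gamma) \geq c\,\tau_U(\gamma)$ for all $\gamma \neq 1$.
\end{lemma}

\startproof
Let $K=T^1S-U$. Take $\delta$ and $T$ from the Junction Lemma, and take
$N$ from the Gap Lemma with $\epsilon=\delta^2/2$. Write
$\ell=\ell(\gamma)$ and $\tau=\tau_U(\gamma)$. We can assume $\tau>0$.
Along the axis of $\gamma$, the matrix $M(0,n\ell)$ is the $n$th power of
a conjugate of $\rho(\gamma)$. Hence
\begin{equation}
\label{gelfand}
\gap(\gamma)=\lim_{n \to \infty}-\frac{1}{n}\log r(M(0,n\ell)).
\end{equation}
Choose a maximal $T$-separated set of times in $[0,n\ell]$ at which the
axis is in $K$. It has at least $n\tau/2T$ members. Cut at every $N$th
one. This gives $k \geq n\tau/2TN-2$ blocks, and two end pieces whose
lengths are bounded independently of $n$. The product of the blocks has
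$r \leq \delta^{-2(k-1)}\epsilon^k \leq 2^{-k}$. So we can take
$c=(\log 2)/2TN$.
\endproof

\begin{lemma}
\label{est1}
If $W$ is empty, or if $\rho$ is dominated over $W$, then $\rho$ is Anosov.
\end{lemma}

\startproof
If $W$ is empty, apply Lemma \ref{est2} with $U$ empty and use Fact 1.
Otherwise let $V$ be an open neighborhood of $W$ as in Fact 2. Take
$\delta$ and $T$ from the Junction Lemma for $K=T^1S-V$. Let $U$ be an
open neighborhood of $W$ whose points stay in $V$ for all times in
$[-T,T]$.

Cut $n$ periods of the axis of $\gamma$ at a maximal $T$-separated set of
times at which it is in $K$. Say there are $k$ cuts. The axis is outside
$U$ within time $T$ of each cut, so $k \leq n\tau_U(\gamma)/T+2$. Each
piece lies in $V$, apart from segments of length at most $T$ at its ends.
Fact 2 and the Junction Lemma give
$$-\log r(M(0,n\ell)) \geq an\ell-b'(k+1),$$
with $a,b'>0$ independent of $\gamma$ and $n$. By Equation \ref{gelfand}
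and Lemma \ref{est2},
$$a\,\ell(\gamma) \leq \gap(\gamma)+\frac{b'}{T}\tau_U(\gamma)
\leq \Big(1+\frac{b'}{cT}\Big)\gap(\gamma).$$
Now Fact 1 applies.
\endproof

\section{The Limiting Flags}

Throughout \S 5 and \S 6, the representation $\rho$ is irreducible and is
a limit of odd Anosov representations $\rho_n$. Passing to a subsequence,
we assume that the $\rho_n$ all give the same spin structure. The limit
curves need not converge to a curve, so we work with their graphs.

\subsection{The Construction}

The graph $\{(t,p_n(t),l_n(t))\}$ is a compact subset of
$\widehat C \times S^2 \times S^2$. Take a subsequential Hausdorff limit
of these graphs. The limit is invariant under $\Gamma$, acting through the
spin structure and $\rho$, and also under the map
$(t,p,l) \to (t+\pi,-p,-l)$. Let $\Lambda$ be a minimal nonempty closed
subset of the limit with the same invariance. Since $\Gamma$ acts
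minimally on $C$, the set $\Lambda$ projects onto $\widehat C$. Note that
$l(p)=0$ for each $(t,p,l) \in \Lambda$.

Let $P_t$ be the set of non-negative multiples of the vectors $p$ which
occur in triples $(t,p,l) \in \Lambda$. Define $L_t$ in the same way
using the covectors. Then
$$P_{t+\pi}=-P_t, \hskip 15 pt L_{t+\pi}=-L_t, \hskip 15 pt
\rho(\gamma)P_t=P_{\gamma t}, \hskip 15 pt
L_t\rho(\gamma)=L_{\gamma^{-1}t}.$$
If $t_n \to t$, then any limit of vectors in $P_{t_n}$ lies in $P_t$, and
similarly for $L_t$. For $l \in L_s$ and $p \in P_t$, Equation
\ref{strict} becomes
\begin{equation}
\label{sign}
l(p) \geq 0 \ \ {\rm if}\ \ s<t<s+\pi, \hskip 30 pt
l(p) \leq 0 \ \ {\rm if}\ \ s-\pi<t<s.
\end{equation}

\begin{lemma}[Spanning]
As $t$ ranges over any nonempty open arc, the sets $P_t$ span $\R^3$ and
the sets $L_t$ span the dual space.
\end{lemma}

\startproof
The span of the sets $P_s$ with $|s-t|<\epsilon$ is independent of
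$\epsilon$ once $\epsilon$ is small. Call it $V_t$. It depends only on
the image of $t$ in $C$. We have $V_s \subset V_t$ for $s$ near $t$, so
the set where $\dim V_t$ is smallest is open. This set is invariant, so
it is all of $C$. Hence $V_t$ is locally constant, and therefore
constant. It is then a nonzero invariant subspace, so it equals $\R^3$.
The dual argument is the same.
\endproof

\begin{lemma}[Separation]
If $s \neq t$ in $\widehat C$, then $P_s \cap P_t=\{0\}$ and
$L_s \cap L_t=\{0\}$.
\end{lemma}

\startproof
There is an open arc of points $u$ such that $u-\pi<t<u<s<u+\pi$. By
Equation \ref{sign}, a vector in $P_s \cap P_t$ is killed by all the
corresponding sets $L_u$. By the Spanning Lemma it is zero. The dual
argument is the same.
\endproof

In particular, nonzero vectors which lie over different points of $C$ are
never proportional. The same goes for covectors. This is the place where
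our groups part ways with Kleinian groups, whose limit curves do get
pinched.

\begin{lemma}
\label{operator}
Let $A$ be a limit operator, and let $x,y \in \widehat C$ be lifts of its
tail and head. After possibly replacing $A$ by $-A$, we have
\begin{equation}
\label{push}
AP_t \subset P_y \ \ {\rm for}\ \ x<t<x+\pi, \hskip 20 pt
L_tA \subset L_x \ \ {\rm for}\ \ y-\pi<t<y.
\end{equation}
Moreover, $AP_t \subset \pm P_y$ and $L_tA \subset \pm L_x$ for all $t$.
If $A$ has rank $1$, then $A=\pm q \otimes l$ with $q \in P_y$ and
$l \in L_x$.
\end{lemma}

\startproof
Let $A$ come from the sequence $\gamma_n$. Along a subsequence, the
$\gamma_n$ converge on $(x,x+\pi)$ to one of the constants $y$ or
$y+\pi$. In the first case they converge on $(x-\pi,x)$ to $y-\pi$, and
so their inverses converge on $(y-\pi,y)$ to $x$. Taking limits gives
Equation \ref{push}. In the second case both conclusions hold for $-A$.

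Consider the points of $\Lambda$ which are limits of points of $\Lambda$
having a different first coordinate. They form a nonempty closed invariant
set. By minimality, this set is $\Lambda$. So the second statement
extends by continuity to the values of $t$ not covered by Equation
\ref{push} and its antipode. The last statement now follows from the
Spanning Lemma.
\endproof

\subsection{Exponential Growth}
\label{growth}

Either the vector or the covector of a flag may fail to grow along a
geodesic. The next lemma says that their product always grows.

\begin{lemma}
\label{grow}
Suppose that $(t_n,p_n,l_n) \to (t,p,l)$ in $\Lambda$, and that
$\gamma_no \to y$, where $t$ and $y$ are different points of $C$. Let
$M_n=\rho(\gamma_n)$. Then
$$\|M_n^{-1}p_n\|\,\|l_nM_n\| \to \infty.$$
\end{lemma}

\startproof
We pass to subsequences freely. Let $\sigma_1,\sigma_2,\sigma_3$ be the
singular values of $M_n$. Let $A=\lim M_n/\sigma_1$ and
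$B=\lim \sigma_3M_n^{-1}$. Then $A$ has head $y$ and $B$ has tail $y$. We
claim that
\begin{equation}
\label{weak}
\sigma_1\|M_n^{-1}p_n\| \to \infty, \hskip 30 pt
\|l_nM_n\|/\sigma_3 \to \infty.
\end{equation}
The unit vectors in the directions $M_n^{-1}p_n$ converge to a vector
$p'$ in some $P_s$. If the first quantity stays bounded, then $Ap'$ is a
nonzero multiple of $p$. Lemma \ref{operator} gives $p \in \pm P_y$, which
contradicts the Separation Lemma. The second claim is proved in the same
way, using $B$.

Suppose that $\sigma_1/\sigma_2 \to \infty$. Then the image of $A$ is
spanned by some $q \in P_y$, and the long axis of the image under $M_n$
of the unit ball converges to the line through $q$. Since $p$ is not
proportional to $q$, there is some $c>0$ with
\begin{equation}
\label{half1}
\|M_n^{-1}p_n\| \geq c/\sigma_2.
\end{equation}
Suppose that $\sigma_2/\sigma_3 \to \infty$. Then the kernel of $B$ is
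the kernel of some $m \in L_y$, and the plane of the two longest axes
converges to this kernel. Since $l$ is not proportional to $m$,
\begin{equation}
\label{half2}
\|l_nM_n\| \geq c\,\sigma_2.
\end{equation}

At least one of the two ratios tends to infinity. If
$\sigma_2/\sigma_3$ stays bounded, we combine Equation \ref{half1} with
the second part of Equation \ref{weak}. If $\sigma_1/\sigma_2$ stays
bounded, we combine Equation \ref{half2} with the first part.

Finally, suppose that both ratios tend to infinity. We have $m(q)=0$ and
$l(p)=0$. If also $l(q)=m(p)=0$, then $l$ and $m$ both vanish on the plane
spanned by $p$ and $q$, and so they are proportional. This is false. If
$l(q) \neq 0$, then $\|l_nM_n\|$ is comparable to $\sigma_1$, and we use
Equation \ref{half1}. If $m(p) \neq 0$, then $\|M_n^{-1}p_n\|$ is
comparable to $1/\sigma_3$, and we use Equation \ref{half2}.
\endproof

\begin{corollary}
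\label{qiirr}
The orbit map of $\rho$ is a quasi-isometric embedding.
\end{corollary}

\startproof
By Lemma \ref{grow} and compactness, there is a $T$ with the following
property. If a geodesic is centered at time $0$, and
$(t,p,l) \in \Lambda$ lies over its tail, then
$$\|M(0,s)^{-1}p\|\,\|lM(0,s)\| \geq 2, \hskip 30 pt s \geq T.$$
When we center the geodesic at time $s$ instead, the normalizations of
$M(0,s)^{-1}p$ and $lM(0,s)$ give a point of $\Lambda$ over the new tail.
So we can iterate the estimate. Apply this to the geodesic through $o$ and
$\gamma o$, cutting the segment between these points into
$k=\lfloor d(o,\gamma o)/T \rfloor$ pieces of length at least $T$. We get
$\|\rho(\gamma)\|\|\rho(\gamma)^{-1}\| \geq 2^k$. This is the lower bound
we need, and the upper bound holds for any representation.
\endproof

\section{Crossings}

\subsection{Supporting Lines}

We call a lifted geodesic $(x,y)$ {\it supporting\/} if there are nonzero
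vectors $p \in P_x$ and $q \in P_y$ such that the covector
$$\omega=\det(p,q,\cdot)$$
is non-negative on $P_t$ whenever $x<t<x+\pi$. By the Separation Lemma,
$\omega \neq 0$. Since $\rho$ preserves the determinant, the supporting
geodesics form a $\Gamma$-invariant set.

\begin{lemma}
\label{cross}
No two supporting geodesics satisfy Equation \ref{acute}.
\end{lemma}

\startproof
Suppose that $x<x'<y<y'<x+\pi$, with data $p,q,\omega$ and
$p',q',\omega'$. Cramer's rule for the four vectors reads
\begin{equation}
\label{cramer}
\omega(p')\,q'=\omega'(q)\,p+\omega(q')\,p'+\big(-\omega'(p)\big)\,q.
\end{equation}
All four coefficients are non-negative. Apply any $l \in L_u$ with
$y<u<y'$. By Equation \ref{sign}, the left side is non-negative and each
term on the right is non-positive. So every term vanishes. The Spanning
Lemma now gives $\omega(p')=\omega(q')=0$. Hence $\omega'=c\,\omega$ for
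some $c \neq 0$.

For $x<t<x'$ we have $\omega \geq 0$ and $\omega' \leq 0$ on $P_t$. For
$x'<t<x+\pi$ both are non-negative on $P_t$. Whatever the sign of $c$, we
find that $\omega$ vanishes on $P_t$ for all $t$ in one of these two arcs.
This contradicts the Spanning Lemma.
\endproof

\begin{lemma}
\label{null}
If $(x,y)$ is null, then $l(q)=0$ for some nonzero $l \in L_x$ and
$q \in P_y$. Also, one of the two lifts of $(x,y)$ is supporting.
\end{lemma}

\startproof
Choose a lift $(x,y)$, and let $AB=0$ as in the definition. By the
Spanning Lemma and Lemma \ref{operator}, the image of $B$ contains a
nonzero $q \in P_y$, and some covector of the form $l'A$ is a nonzero
$l \in L_x$. Then $l(q)=0$.

The covector $l$ comes from a triple in $\Lambda$, so $l(p)=0$ for some
nonzero $p \in P_x$. Hence $\det(p,q,\cdot)=c\,l$ with $c \neq 0$. If
$c>0$, then $(x,y)$ is supporting, by Equation \ref{sign}. If $c<0$, then
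$\det(-p,-q,\cdot) \in L_{x+\pi}$, and so the antipodal lift is supporting.
\endproof

\subsection{Planar Geodesics}

Let $E$ be the projection attached to a planar geodesic, and choose a lift
$(x,y)$ of this geodesic. Equation \ref{push} holds for $E$ itself. Indeed,
if it held for $-E$, we could find a nonzero $q \in P_y$ in the image of
$E$. Taking $t=y$ would give $-q \in P_y$, contrary to the Separation
Lemma.

Let $E$ come from the sequence $\gamma_n$, and let $B$ be a limit operator
coming from the inverses. Then $EB=BE=0$, so $B$ has rank $1$. By Lemma
\ref{operator}, we have $B=\pm v \otimes m$ with $v \in P_x$ and
$m \in L_y$. Thus $v$ spans the kernel of $E$, and the kernel of $m$ is the
image of $E$. In other words,
\begin{equation}
\label{proj}
Eq=q-\frac{m(q)}{m(v)}\,v, \hskip 30 pt m(v)<0.
\end{equation}
The sign of $m(v)$ comes from Equation \ref{sign}.

\begin{lemma}
\label{ratio}
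Suppose that the geodesic $(s,t)$ crosses the planar geodesic $(x,y)$. Let
$l \in \pm L_s$ and $q \in \pm P_t$ be nonzero. Then $l(q) \neq 0$ and
$$0<\frac{l(v)\,m(q)}{l(q)\,m(v)} \leq 1.$$
\end{lemma}

\startproof
The signs of $l$ and $q$ do not matter. So we can take $l \in L_s$ and
$q \in P_t$, with $y-\pi<s<y$ and $x<t<x+\pi$. By Equation \ref{proj},
$$l(q)=l(Eq)+\frac{l(v)\,m(q)}{m(v)}.$$
The first term is non-negative because $Eq \in P_y$. It suffices to show
that the second term is positive.

Since the geodesics cross, either $s<x$ and $t<y$, or else $s>x$ and
$t>y$. In both cases $l(v)m(q) \leq 0$, by Equation \ref{sign}. If
$m(q)=0$, then $q=Eq \in P_y$. If $l(v)=0$, then $l=lE \in L_x$. The
Separation Lemma rules out both of these.
\endproof

\begin{lemma}
\label{planar}
A planar geodesic crosses no null geodesic and no planar geodesic.
\end{lemma}

\startproof
The null case follows from Lemmas \ref{null} and \ref{ratio}. Suppose that
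two planar geodesics cross, with data $E,v,m$ and $E',v',m'$. After
possibly swapping them, we can choose lifts as in Equation \ref{acute}.
Lemma \ref{ratio}, applied to the geodesic from $y'$ to $x'$, gives
$$\kappa:=\frac{m'(v)\,m(v')}{m'(v')\,m(v)} \in (0,1].$$
We will find a nonzero $w \in P_y$ with $E'w=w$. Since
$E'P_y \subset P_{y'}$, this contradicts the Separation Lemma.

Suppose $\kappa=1$. The vector $w=Ev'$ is nonzero and lies in $P_y$. We
have $m'(w)=(1-\kappa)m'(v')=0$. Hence $E'w=w$.

Suppose $\kappa<1$. The matrix $EE'$ kills $v'$ and fixes
$\ker m \cap \ker m'$. By Equation \ref{proj} its trace is $1+\kappa$. So
its eigenvalues are $1,\kappa,0$, and its powers converge to a projection
$F$ onto the line $\ker m \cap \ker m'$. We have $E'P_t \subset P_{y'}$ for
$x'<t<x'+\pi$, and this includes $t=y$. Also $EP_{y'} \subset P_y$. Hence
$FP_t \subset P_y$ for all these $t$. By the Spanning Lemma, the image of
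$F$ contains a nonzero $w \in P_y$. Again $E'w=w$.
\endproof

\begin{corollary}
\label{webirr}
$W$ is a web.
\end{corollary}

\startproof
Take the supporting lifts of the null geodesics, together with both lifts
of the planar geodesics. This set is invariant. By Lemmas \ref{cross} and
\ref{planar}, it avoids Equation \ref{acute}, and hence so does its closure
$\widehat W$. By Lemma \ref{null}, the projection of $\widehat W$ is $W$.
\endproof

\subsection{Bending}

Now we prove Theorem \ref{bend}. We take $\rho_n=\rho$ for all $n$, so that
$P_t$ is the ray through $p(t)$. The geodesics in the theorem are those
with a supporting lift. The supporting lifts form a closed set, so we have
a web by Lemma \ref{cross}. It remains to find a leaf.

Fix an arc $[a,b]$ of length less than $\pi$. By Equation \ref{strict},
some covector $l$ is positive on $p([a,b])$. Take a nonzero covector
$\omega$ which kills $p(a)$ and $p(b)$. By the Spanning Lemma, the function
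$\omega(p(t))/l(p(t))$ is not identically zero on $[a,b]$. After possibly
changing the sign of $\omega$, it has a negative minimum at an interior
point $y$. Adding a multiple of $l$ to $\omega$, we get a nonzero covector
which is non-negative on $p([a,b])$ and kills $p(y)$. We rename it
$\omega$.

Now we zoom in on $y$. Choose $\gamma_n$ so that the points $\gamma_no$
tend to $y$ within a bounded distance of a geodesic ray. Along a
subsequence, the arcs $\gamma_n^{-1}[a,b]$ converge to a half circle
$[x',x'+\pi]$, and the points $\gamma_n^{-1}y$ converge to an interior
point $y'$. Any limit $\omega'$ of the normalized covectors
$\omega\rho(\gamma_n)$ is non-negative on $p([x',x'+\pi])$ and kills
$p(y')$. It also kills $p(x')$, because $p(x'+\pi)=-p(x')$. So $\omega'$ is
a multiple of $\det(p(x'),p(y'),\cdot)$. According to the sign of the
multiple, either $(x',y')$ or its antipode is supporting. This proves
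Theorem \ref{bend}.

\section{The End of the Proof}

\subsection{The Reducible Case}

The conclusions in this section are close to what is known from
[{\bf Bar\/}] and [{\bf BF\/}]. I include direct proofs in our terms. Let
$\rho$ be a limit of odd Anosov representations which is completely
reducible but not irreducible.

\begin{lemma}
\label{radial}
Up to conjugacy, $\rho=\chi^{-1/2}j \oplus \chi$, where
$j:\Gamma \to SL_2(\R)$ lifts a cocompact Fuchsian representation and
$\chi$ is a positive character. For each $\gamma$, the number
$\chi(\gamma)$ is at most the spectral radius of the $2 \times 2$ block.
\end{lemma}

\startproof
Since $\rho$ is faithful, it is not diagonal. So it is the sum of a
$2 \times 2$ block and a character $\chi$. The projectivization of the
block is faithful, because its kernel is central in $\Gamma$. It has no
elliptic elements, because all the eigenvalues of $\rho$ are limits of real
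numbers. A non-elementary group of isometries of $\H^2$ without elliptic
elements is discrete. The quotient surface has fundamental group $\Gamma$,
so it is closed and orientable. Hence the block has positive determinant.
This proves the first statement.

If $\tr j(\gamma)<0$, then $\chi(\gamma)$ is the only positive eigenvalue
of $\rho(\gamma)$. By Lemma \ref{dich} it is a limit of middle eigenvalues,
and the inequality follows. Suppose $\gamma \neq 1$ and
$\tr j(\gamma)>0$. Let $q \otimes l$ be the projection onto the top
eigenline of $j(\gamma)$. Since $j$ preserves no nonzero convex cone inside
a half plane, there is some $h \in \Gamma$ with $l(j(h)q)<0$. Then
$\tr j(\gamma^nh)<0$ for large $n$. We apply the inequality to
$\gamma^nh$, take $n$th roots, and let $n \to \infty$.
\endproof

\begin{lemma}
\label{webred}
In the reducible case no two geodesics of $W$ cross. In particular, $W$ is
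a web.
\end{lemma}

\startproof
Use the boundary map of $j$ to identify $C$ with the projective line. Any
limit of rescaled elements of $\rho(\Gamma)$ has the form $A' \oplus b$,
and Lemma \ref{radial} says that $|b|$ is at most the spectral radius of
$A'$. For a limit operator this forces $A' \neq 0$. So $A'$ has rank $1$,
its kernel is the tail, and its image is the head. Hence there are no null
geodesics.

For a planar geodesic $(x,y)$ we have $E=\Pi \oplus 1$, where $\Pi$ is the
projection onto $y$ along $x$. Suppose two planar geodesics cross. Then
$EE'=\Pi\Pi' \oplus 1$ is a limit of rescaled elements of $\rho(\Gamma)$.
The spectral radius of $\Pi\Pi'$ is $\cos^2(\theta/2)$, where
$\theta \in (0,\pi)$ is the angle of crossing in the metric given by $j$.
This is less than $1$, a contradiction. Since crossing is an open
condition, we are done.
\endproof

\subsection{Putting it Together}

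Theorem \ref{qi} holds for Anosov representations by Fact 1, so let
$\rho \in \partial \cal A$. By Fact 4 and Lemma \ref{dich}, the
representation $\rho$ is a limit of odd ones. Its semisimplification
$\rho_0$ is a limit of conjugates of $\rho$, so $\rho_0$ is also a limit of
odd representations. It has the same eigenvalues as $\rho$, so
$\rho_0 \in \partial \cal A$ by Fact 1.

If $\rho$ is irreducible, Theorem \ref{qi} is Corollary \ref{qiirr}.
Otherwise $\rho$ is block triangular in some basis, and Lemma \ref{radial}
describes its diagonal blocks. Then
$\|\rho(\gamma)\|\|\rho(\gamma)^{-1}\|$ is at least a constant times
$\|j(\gamma)\|\|j(\gamma)^{-1}\|$, which grows exponentially with word
length. This completes the proof of Theorem \ref{qi}.

Now suppose $\rho=\rho_0$. The set $W$ is a web by Corollary \ref{webirr}
or Lemma \ref{webred}. Lemma \ref{est1} says that $W$ is nonempty and gives
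Statement 1. Lemma \ref{est2} is Statement 2. This proves Theorem
\ref{main}.

For Corollary \ref{finite} we can assume that $\rho \in \partial \cal A$
and replace $\rho$ by $\rho_0$. If two eigenvalues of $\rho(\gamma)$ have
the same modulus, then $\gap(\gamma)=0$ or $\gap(\gamma^{-1})=0$. By
Statement 2, the corresponding oriented closed geodesic lies in $W$.
Distinct closed orbits carry distinct ergodic measures, so Theorem
\ref{thin} gives the bound.

\section{References}

{\parindent 0pt \parskip 9pt

[{\bf Bar\/}] T. Barbot, {\it Three-dimensional Anosov flag manifolds\/},
Geom. Topol. {\bf 14\/} (2010)

[{\bf BD\/}] S. Bronstein, C. Davalo, {\it Anosov deformations of Barbot
representations\/}, arXiv 2502.09107 (2025)

[{\bf BF\/}] M. Bobb, J. Farre, {\it Boundary of Anosov coaffine
representations\/}, arXiv 2610.14897 (2026)

[{\bf BG\/}] J. Bochi, N. Gourmelon, {\it Some characterizations of
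domination\/}, Math. Z. {\bf 263\/} (2009)

[{\bf BKM\/}] B. B\'ar\'any, A. K\"aenm\"aki, I. D. Morris,
{\it Domination, almost additivity, and thermodynamic formalism for planar
matrix cocycles\/}, Israel J. Math. {\bf 239\/} (2020)

[{\bf BLV\/}] T. Barbot, G.-S. Lee, V. P. Val\'erio, {\it Pappus theorem,
Schwartz representations and Anosov representations\/}, Ann. Inst. Fourier
{\bf 68\/} (2018)

[{\bf BPS\/}] J. Bochi, R. Potrie, A. Sambarino, {\it Anosov
representations and dominated splittings\/}, J. Eur. Math. Soc.
{\bf 21\/} (2019)

[{\bf CG\/}] S. Choi, W. Goldman, {\it Convex real projective structures on
closed surfaces are closed\/}, Proc. Amer. Math. Soc. {\bf 118\/} (1993)

[{\bf GM\/}] W. Goldman, J. Millson, {\it Local rigidity of discrete groups
acting on complex hyperbolic space\/}, Invent. Math. {\bf 88\/} (1987)

[{\bf GW\/}] O. Guichard, A. Wienhard, {\it Anosov representations: domains
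of discontinuity and applications\/}, Invent. Math. {\bf 190\/} (2012)

[{\bf K\/}] A. Katok, {\it Invariant measures of flows on oriented
surfaces\/}, Soviet Math. Dokl. {\bf 14\/} (1973)

[{\bf KLP\/}] M. Kapovich, B. Leeb, J. Porti, {\it Anosov subgroups:
dynamical and geometric characterizations\/}, Eur. J. Math. {\bf 3\/} (2017)

[{\bf KP\/}] F. Kassel, R. Potrie, {\it Eigenvalue gaps for hyperbolic
groups and semigroups\/}, J. Mod. Dyn. {\bf 18\/} (2022)

[{\bf Lab\/}] F. Labourie, {\it Anosov flows, surface groups and curves in
projective space\/}, Invent. Math. {\bf 165\/} (2006)

[{\bf LLS\/}] G.-S. Lee, J. Lee, F. Stecker, {\it Anosov triangle
reflection groups in $SL(3,\R)$\/}, arXiv 2106.11349

[{\bf R\/}] C. Reid, {\it Boundary currents of Hitchin components\/},
arXiv 2504.12294 (2025)

[{\bf S0\/}] R. E. Schwartz, {\it Pappus's Theorem and the Modular
Group\/}, Publ. IHES {\bf 78\/} (1993)

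[{\bf S1\/}] R. E. Schwartz, {\it Patterns of Geodesics, Shearing, and
Anosov Representations of the Modular Group\/}, arXiv 2412.18457

[{\bf S2\/}] R. E. Schwartz, {\it On Pappus and Anosov Representations of
the Modular Group\/}, arXiv 2605.15317 (2026)

[{\bf T\/}] W. Thurston, {\it The Geometry and Topology of Three
Manifolds\/}, Princeton University Notes (1978)

[{\bf TU\/}] G. Thorbergsson, M. Umehara, {\it Inflection points and double
tangents on anti-convex curves in the real projective plane\/},
arXiv math/0607225
\par}

\end{document}
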